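# A classification of strategyproof rules in Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each of $n$ agents reports a point of $\mathbb R^d$, a rule selects one point, and each agent wants it to be close to her own. We determine all continuous strategyproof rules, for all $n$ and $d$. They are the orthogonal direct sums of rules of three explicit kinds: Moulin's one-dimensional rules, planar *twisted medians*, and *arbitrated projections* onto convex sets. We assume no anonymity, unanimity, efficiency, translation equivariance or bounded influence. By a continuity theorem of Jia, the classification covers every unanimous strategyproof map. One consequence is that the planar theorem of Kim and Roush (1984) holds in every dimension when $n\ge3$.

## 1. Introduction

Let $E$ be a Euclidean space of finite dimension $d$. A map $f:E^n\to E$ is *strategyproof* if
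$$|x_i-f(x)|\le |x_i-f(a,x_{-i})|\qquad\text{for all }x,\ i,\ a.$$
A **rule** is a continuous strategyproof map.

For a unit vector $e$, write $z^e=\langle z,e\rangle$, $x^e=(x_1^e,\dots,x_n^e)$ and $f^e=\langle f,e\rangle$. We abbreviate $z^{e_k}$ to $z^k$. The profile $x+v$ is obtained by adding $v$ to every report. We write $P_K$ for nearest-point projection onto a closed convex set $K$, and $t_+=\max\{t,0\}$.

### Previous results

Moulin [M] classified the rules on a line. Multidimensional characterizations are known for richer domains of separable preferences [BJ, BGS]. There the domain itself supplies coordinate axes, which Euclidean preferences do not.

For Euclidean preferences, Kim and Roush [KR] proved that anonymous rules **in the plane** are generalized coordinate-wise medians; see also [PSS]. Work without anonymity has imposed other restrictions: Pareto optimality in the plane [S], group strategyproofness [BLL, TYZ], or two agents and translation equivariance [L1].

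The strongest previous result in arbitrary dimension is due to Jia [J]. For $n\ge3$, a rule that is anonymous, unanimous and translation-equivariant, and has bounded individual influence, is a coordinate-wise order statistic. (*Bounded individual influence* means that, with the other reports fixed, each agent can attain only a bounded set of outcomes.) Jia asks for characterizations without the last two assumptions. We remove all four.

Jia also proved that a strategyproof map is continuous if and only if its range is convex [J, Theorem 7.1]. Thus every unanimous strategyproof map is a rule. The proof of our main theorem does not use this result.

### The three families

**Scalar rules.** A *min–max function* is an expression formed from variables $t_i$ and constants in $[-\infty,\infty]$ using $\min$ and $\max$. It is either finite everywhere or identically $\pm\infty$. A scalar rule is a finite min–max function on $\mathbb R^n$.

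**Twisted medians.** Fix two orthonormal frames in an oriented plane. Given three points, take their coordinate-wise median in the first frame if the triple is positively oriented, and in the second frame otherwise. The points are the reports of three designated agents, or the reports of two designated agents and a fixed point.

**Arbitrated projections.** Let $K$ be a nonempty closed convex set, and let $e_1,\dots,e_m$ be orthonormal vectors, $m\ge0$, such that
$$(P_Kv)^k=0\quad\text{whenever }v^k\ge0. \tag{1}$$
Equivalently, $K$ lies in $\{z^k\le0\}$ and contains its own orthogonal projection onto $e_k^\perp$.

After renumbering the agents, call agent 1 a *principal*. The *anchor* $o$ is either a fixed point or the report $x_2$ of a second principal. In the latter case $K$ must be a cone. Let $\gamma_1,\dots,\gamma_m$ be min–max functions involving only non-principal agents. Put
$$f(x)=o+P_K(x_1-o)+\sum_{k=1}^m\bigl(\min\{x_1^k,\gamma_k(x^k)\}-o^k\bigr)_+e_k. \tag{2}$$
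Thus agent 1 chooses her favorite point of $o+K$, after the non-principals have decided how far to extend this set in each direction $e_k$.

### Results

**Theorem 1.** *A map $f:E^n\to E$ is continuous and strategyproof if and only if there is an orthogonal decomposition $E=V_1\oplus\dots\oplus V_s$ such that*
$$f(x)=\sum_{j=1}^s f_j(P_{V_j}x_1,\dots,P_{V_j}x_n),$$
*where each $f_j$ is a scalar rule, a twisted median or an arbitrated projection on $V_j$.*

The last two families contain unanimous rules that are not coordinate-wise in any frame. One example is a twisted median whose frames have different axes. Another, in the plane, is (2) with $o=x_2$, $K=\{z^1\le0\le z^1+z^2\}$, $m=1$ and $\gamma_1(t)=t_3$.

**Corollary 2 (Kim–Roush in every dimension).** *For $n\ge3$, the anonymous rules are exactly the finite-valued maps given in one orthonormal basis by*
$$f^k(x)=\operatorname{med}(x_1^k,\dots,x_n^k,\alpha_{k,0},\dots,\alpha_{k,n}),\qquad \alpha_{k,j}\in[-\infty,\infty].$$
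*For $n=2$, the only additional summands are $x_2+P_K(x_1-x_2)$ with $K$ a self-dual cone.*

**Corollary 3.** *Every unanimous strategyproof map with bounded individual influence is a direct sum of scalar rules and twisted medians.*

The *approximation ratio* of a map is the supremum, over profiles, of its cost divided by the optimal cost.

**Corollary 4.** *Let $n\ge3$ and $d\ge1$.*

*(a) If the cost is any monotone norm of the vector of distances, the coordinate-wise median has the least ratio among anonymous strategyproof maps.*

*(b) If the cost is the sum of distances, the least ratio among all strategyproof maps is attained by one of the finitely many rules*
$$f^k(x)=\max_{S\in\mathcal W_k}\min_{i\in S}x_i^k,$$
*where each $\mathcal W_k$ is an upward-closed family containing exactly one of each pair of complementary coalitions.*

Part (a) was known in the plane [GH], and for the sum of distances in all dimensions [J]. Part (b) reduces the fixed-population optimum without anonymity to a finite comparison. That optimum is known in the plane [L2] and is posed as an open problem for higher dimensions in [J]. We do not evaluate it in closed form.

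### Method

Magnifying a rule at almost any point of its range gives a translation-equivariant *tangent rule*. These tangent rules are, up to sign, the gradients of a family of convex functions, and they determine the original rule. The key step is that locally only finitely many tangent rules occur. The range is therefore tiled by convex cells, and we determine how the cells fit together. Freezing one agent turns an equivariant rule into a general rule with one fewer agent, which gives an induction on $n$.

The use of monotonicity under common translations comes from [J, Appendix A]. Lemma 2.4 is an integrated form of the transport identity in [J, Appendix B]. Cone projections appear in this context in [BLL, L1], and the two orientations of a triangle appear in an argument of [L2]. Our claim is the completeness of the list, rather than priority for each example.

## 2. Preliminaries

We use the following standard facts [KR; PSS; J, Section 2]. Fix the reports outside a nonempty coalition. The set $M$ of outcomes that the coalition can attain under a rule is closed and convex. If all its members report $a$, the outcome is $P_Ma$. Consequently:

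- A rule is 1-Lipschitz in each report. Its range $C$ is closed and convex, and $f(a,\dots,a)=P_Ca$.
- Freezing reports, or merging agents into blocks with a common report, gives a rule.
- **Radial invariance:** if $f(x)=y$, replacing $x_i$ by $y+t(x_i-y)$ with $t\ge0$ preserves the outcome.
- $\nabla_{x_i}\frac12|x_i-f(x)|^2=x_i-f(x)$.

Call a rule *equivariant* if $f(x+v)=f(x)+v$. By radial invariance, an equivariant rule is positively homogeneous.

On a line, every response is projection onto an interval. A rule is therefore strategyproof for all single-peaked preferences. By [M], the one-dimensional rules are exactly the scalar rules, and the anonymous ones are medians with $n+1$ constants. Every min–max function satisfies
$$s=\max\bigl\{s|_{t_i=-\infty},\ \min\{t_i,\,s|_{t_i=+\infty}\}\bigr\}. \tag{3}$$

**Lemma 2.1.** *A Lipschitz map $f$ is a rule if and only if, almost everywhere, each partial Jacobian $D_if$ is symmetric, positive semidefinite, and satisfies $D_if\,(x_i-f(x))=0$.*

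*Proof.* A convex projection is the gradient of a convex function and is constant along normal rays. This proves necessity.

Conversely, for almost every $x_{-i}$, the response $T=f(\cdot,x_{-i})$ satisfies the conditions almost everywhere. The function $u(a)=\langle a,Ta\rangle-\frac12|Ta|^2$ then has gradient $T$ and is convex. The inequality $u(a)\ge u(b)+\langle Tb,a-b\rangle$ says $|a-Ta|\le|a-Tb|$. Continuity extends this to all $x_{-i}$. ∎

In particular, suppose $f^e(x)=s(x^e)$ whenever $t=x^e$ lies in some open set. Almost everywhere on that set,
$$D_if\,e=(\partial_is)e,\qquad \partial_is\ge0,\qquad (\partial_is)(t_i-s)=0. \tag{4}$$

A subspace $V$ **splits** $f$ if $P_Vf(x)$ depends only on the vectors $P_Vx_i$. Since the Jacobians are symmetric, $V^\perp$ then splits $f$ too. So $f$ is a direct sum of rules on $V$ and $V^\perp$, called its *factors*. A rule is **irreducible** if no proper nonzero subspace splits it. Every rule is a direct sum of irreducible rules.

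**Proof of sufficiency in Theorem 1.** Direct sums of rules are rules, since squared distances add.

On a collinear triple, the coordinate-wise median in any frame is the middle point. So a twisted median is continuous and Lipschitz. Off a null set it agrees locally with a rule, and Lemma 2.1 applies.

The map $o+P_K(x_1-o)$ is a rule. For $o=x_2$ this follows from Moreau's identity, with $K^*$ the dual cone:
$$x_2+P_K(x_1-x_2)=x_1+P_{K^*}(x_2-x_1). \tag{5}$$
Now consider (2) on an open set where each $x_1^k-o^k$ has a fixed nonzero sign. Let $V$ be spanned by the $e_k$ with positive sign. By (1), $f$ agrees there with the direct sum of the scalar rules $\max\{o^k,\min\{x_1^k,\gamma_k\}\}$ on $V$ and the projection rule for $K\cap V^\perp$ on $V^\perp$. Lemma 2.1 applies again. ∎

**Lemma 2.2.** *Suppose a rule has the form*
$$f(x)=o+P_K(x_1-o)+\sum_k\tau_k(x^k)e_k,$$
*where $o,K,e_k$ are as in (2) and $\tau_k=0$ when $x_1^k\le o^k$. Then $f$ is an arbitrated projection.*

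*Proof.* The Lipschitz function $s=o^k+\tau_k$ of $t=x^k$ equals $f^k$ where $t_1>o^k$, and equals $o^k$ elsewhere. By (4) and Lemma 2.1, it is a scalar rule. By (3), $s=\max\{o^k,\min\{t_1,\gamma\}\}$ with $\gamma=s|_{t_1=+\infty}$.

If $o=x_2$, put $\gamma'=\gamma|_{t_2=-\infty}$. Then $\gamma'\le\gamma\le\max\{\gamma',t_2\}$, so replacing $\gamma$ by $\gamma'$ does not change $s$. ∎

**Lemma 2.3.** *Suppose two rules satisfy $g-g'=\phi e$, with $e$ a fixed unit vector. Then $\phi(r)$ depends only on $r^e$. Where $\phi\ne0$, so do $g^e(r)$ and $g'^e(r)$.*

*Proof.* The function
$$\tfrac12|r_i-g'|^2-\tfrac12|r_i-g|^2=\phi\cdot\bigl(r_i^e-\tfrac12(g^e+g'^e)\bigr)$$
has $r_i$-gradient $\phi e$. Hence the function and its gradient are both unchanged when $r_i$ moves orthogonally to $e$. Apply this to each $i$. ∎

**Lemma 2.4.** *For a two-agent rule $h$ and $c\in[a,b]$,*
$$h(a,b)+h(c,c)=h(a,c)+h(c,b).$$

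*Proof.* In this proof subscripts denote coordinates. By Lemma 2.1, the distribution $T_{ijk}=\partial_{a_j}\partial_{b_k}h_i$ is symmetric in all three indices. The same lemma gives
$$\partial_{a_j}\tfrac12|h|^2=\sum_i a_i\,\partial_{a_j}h_i,\qquad \partial_{b_k}\tfrac12|h|^2=\sum_i b_i\,\partial_{b_k}h_i.$$
Equating mixed derivatives yields $\sum_i(a_i-b_i)T_{ijk}=0$.

The map $(c,u,s,t)\mapsto(a,b)=(c+su,c+tu)$ is a submersion on $s<0<t$, so the distributional chain rule applies. Since $u=(a-b)/(s-t)$,
$$\partial_s\partial_t\,h_i(c+su,c+tu)=\sum_{j,k}u_ju_kT_{ijk}=0.$$
By continuity, the alternating sum over the corners of every $(s,t)$-rectangle in this region vanishes. Let one corner tend to $(0,0)$. ∎

## 3. Tangent rules

In Sections 3 and 4, $f$ is a rule whose range $C$ has nonempty interior $\Omega$. Define
$$G_z(r)=\{w\in E: f(z+r-w)=z\}\qquad(z\in E,\ r\in E^n).$$
This relation is closed, and $G_z(r+v)=G_z(r)+v$.

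A *blow-up* at $z\in C$ is a locally uniform limit of the maps $r\mapsto(f(z+\varepsilon r)-z)/\varepsilon$ along a sequence $\varepsilon\downarrow0$. Blow-ups exist by Arzelà–Ascoli, and they are rules.

**Lemma 3.1.** *Every blow-up $g$ at $z$ satisfies $g(r)\in G_z(r)$. For each $r$ there is a closed convex function $\psi_r$, finite exactly on $C$ and Lipschitz there, with $G_z(r)=-\partial\psi_r(z)$. Moreover,*
$$f(x)=\arg\min_{z\in C}\bigl(\tfrac12|z|^2+\psi_x(z)\bigr). \tag{6}$$

*Proof.* If $f(z+\varepsilon r)=z+\varepsilon w$, radial invariance gives $w\in G_{z+\varepsilon w}(r)$. Passing to the limit proves the first claim. Thus $G_z(r)$ has an element of norm at most $\sum_i|r_i|$ when $z\in C$. It is empty when $z\notin C$.

After mollifying $f$, the map $y\mapsto f(y+r)$ has a symmetric positive semidefinite Jacobian. It is therefore cyclically monotone, and this property passes to the limit.

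Take a finite cycle of pairs with $w_j\in G_{z_j}(r)$. Radial invariance gives $f(z_j-tw_j+tr)=z_j$ for $t>0$. Hence
$$\sum_j\langle z_j-tw_j,\ z_{j+1}-z_j\rangle\le0.$$
Letting $t\to\infty$ shows that $z\mapsto-G_z(r)$ is cyclically monotone. By Rockafellar's theorem [R, Theorem 24.8], it is contained in the subdifferential of a closed proper convex function $\psi_r$.

Conversely, let $-w\in\partial\psi_r(z)$ and put $z'=f(z+r-w)$. Then $w+z'-z\in G_{z'}(r)$. Monotonicity of $\partial\psi_r$ forces $z'=z$, so $w\in G_z(r)$.

The assertions about the domain and the Lipschitz property now follow from the first paragraph. Finally, $f(x)=z$ is equivalent to $z\in G_z(x)$, which is (6). ∎

Call $z\in\Omega$ *regular* if $\psi_r$ is differentiable at $z$ for every rational profile $r$. Almost every point is regular. At a regular point the blow-up is unique. We call it the **tangent rule** $g_z$. It is equivariant because $G_z(r+v)=G_z(r)+v$.

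**Proposition 3.2.** *Every point of $\Omega$ has a neighborhood in which only finitely many tangent rules occur.*

*Proof.* Suppose $C$ contains the ball $B(z_0,3\rho)$. We consider regular points $z,z'\in B(z_0,\rho/8)$.

*Step 1: two blocks.* Divide the agents into two blocks, and let $h$ be the merged rule. The merged tangent rules at $z,z'$ have the forms $b+P_K(a-b)$ and $b+P_{K'}(a-b)$ for closed convex cones $K,K'$. For a unit vector $v$, put
$$p=P_Kv,\qquad q=v-p,\qquad p'=P_{K'}v.$$
Then $p\perp q$, and Lemma 3.1 gives $h(z+q,z-p)=z$.

Put $a=z+2\rho q\in C$ and $z_1=z+\rho q$. Radial invariance gives $h(a,z-p)=z$. The convex set $h(a,E)$ contains $z$ and $a$, hence $z_1$. The vector $-p$ lies in its normal cone at $z$. Since $p\perp q$, it lies in the normal cone at $z_1$ as well. So $h(a,z_1-p)=z_1$, and radial invariance gives $h(z_1+q,z_1-p)=z_1$.

Thus $p\in G_{z_1}(r)$, where $r$ is the two-block profile $(v,0)$. Monotonicity gives $\langle p-p',z_1-z'\rangle\le0$, whence $\langle p-p',q\rangle\le\frac14|p-p'|$. Therefore
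$$|p|^2-|p'|^2=|q+p-p'|^2-|q|^2\le|p-p'|^2+\tfrac12|p-p'|. \tag{7}$$

The left side is a $C^1$ function of $v$, homogeneous of degree two, with gradient $2(p-p')$. Suppose its maximum $\mu$ on the unit sphere is positive. At a maximizer, $p-p'=\mu v$. Then (7) gives $\mu\le\mu^2+\mu/2$, so $\mu\ge\frac12$.

We may interchange $z$ and $z'$. Hence distinct cones that occur give functions $|P_Kv|^2$ at uniform distance at least $\frac12$ on the sphere. These functions are uniformly bounded and uniformly Lipschitz, so only finitely many occur.

*Step 2: all profiles.* It remains to show that $g_z=g_{z'}$ whenever they agree on profiles with at most two distinct reports. Put
$$\phi=\langle g_z-g_{z'},\ z'-z\rangle.$$
This function is nonnegative by monotonicity. It is also translation-invariant and positively homogeneous.

Suppose inductively that $\phi$ vanishes on profiles with fewer than $l\ge3$ distinct reports, and merge the agents into $l$ blocks. Lemma 2.4 gives, in any two positions,
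$$\phi(a,b,w)=\phi(a,c,w)+\phi(c,b,w)\qquad(c\in[a,b]). \tag{8}$$
In particular, moving one report toward another cannot increase $\phi$.

Take $c=(a+b)/2$, and write $w=(w_3,\dots,w_l)$. Moving every $w_j$ halfway toward $b$ shows that $\phi(c,b,w)\ge\frac12\phi(a,b,w)$. With $a'=(a+w_3)/2$, we similarly get
$$\phi(a,c,w)=\phi(a',c,w)+\phi(a,c,a',w_4,\dots,w_l)\ge\phi(a',c,w)+\tfrac12\phi(a,b,w).$$
Comparison with (8) gives $\phi(a',c,w)=0$. The profile $(a',c,w)$ is arbitrary, which completes the induction.

So $\phi\equiv0$, and both subgradient inequalities between $z$ and $z'$ are equalities. Hence $g_{z'}(r)\in G_z(r)$ for all $r$. Regularity gives $g_{z'}=g_z$. ∎

## 4. Cells, walls and the boundary

For a tangent rule $g$, put
$$Z_g=\{z: g(r)\in G_z(r)\text{ for all }r\}=\bigcap_r\arg\min\bigl(\psi_r+\langle g(r),\cdot\rangle\bigr).$$
This set is closed and convex, and each $\psi_r$ is affine on it. A regular point $z$ belongs to it exactly when $g_z=g$.

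The sets $Z_g$ with nonempty interior are the **cells**, and their rules are the *cell rules*. By Proposition 3.2, the cells cover $\Omega$, are locally finite in $\Omega$, and have disjoint interiors. The formula for $Z_g$ shows that the intersection of two cells is a face of each. By (6), the cells and their rules determine $f$.

A **wall** is a $(d-1)$-dimensional intersection of two cells. Choose a separating hyperplane for each pair of cells. In a ball with closure in $\Omega$, finitely many of these hyperplanes cut the ball into pieces, each contained in one cell. So a segment in general position passes from cell to cell through walls. We will use the following principle.

> **(P)** Let $V$ be a subspace. Suppose an attribute of the cell rules is unchanged across every wall whose normal is not in $V$. Then two cells have the same attribute whenever the projections of their interiors onto $V$ intersect.

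Indeed, the indicator of the union of the cells with a given attribute has zero distributional derivative along $V^\perp$, and $\Omega$ is convex.

An *order chamber* is an open subset of $\mathbb R^n$ defined by a strict ordering of the coordinates. A unit vector $e$ is a **partial axis** of an equivariant rule $g$ if there are an agent $i$ and an order chamber $O$ such that $g^e(r)=r_i^e$ whenever $r^e\in O$.

If $g^e(r)=s(r^e)$ for $r^e$ in an open set, equivariance gives $\sum_i\partial_is=1$. By (4) and continuity,
$$s(t)\in\{t_1,\dots,t_n\} \tag{9}$$
on that set. In particular, if $\mathbb Re$ splits $g$, then $e$ is a partial axis.

**Lemma 4.1.** *Let the unit normal $e$ of a wall point from the cell of $g$ to the cell of $g'$. Then*
$$g(r)-g'(r)=\phi(r^e)e,$$
*where the* **jump** *$\phi$ is continuous, nonnegative and not identically zero. On each order chamber, either $\phi=0$, or $g^e=r_i^e$ and $g'^e=r_j^e$ for fixed $i\ne j$.*

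*Proof.* Continuity and convexity of $\psi_r$ show that $g(r)-g'(r)$ is a nonnegative multiple of $e$. Apply Lemma 2.3.

Let $O$ be an order chamber and $U$ a component of $O\cap\{\phi>0\}$. By (9), we have $g^e=r_i^e$ and $g'^e=r_j^e$ on $U$, with fixed $i\ne j$. Since $t_i-t_j$ does not vanish in $O$, the set $U$ is both open and closed in $O$. So $U=O$. ∎

Thus a wall normal is a partial axis of both adjacent rules. Every jump is nonlinear, and takes the value 1 somewhere on $[0,1]^n$.

**Lemma 4.2.** *Suppose $V$ splits an equivariant rule $g$, and $e\notin V\cup V^\perp$ is a partial axis. Then, for some $i$, the identity $\langle g(r),u\rangle=\langle r_i,u\rangle$ holds for all $r$ and each $u\in\{P_Ve,P_{V^\perp}e,e\}$.*

*Consequently, if the factor on $V$ is irreducible and is not a scalar dictatorship $t\mapsto t_i$, every partial axis lies in $V\cup V^\perp$.*

*Proof.* On the open set $\{r^e\in O\}$,
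$$\langle g(r)-r_i,P_Ve\rangle+\langle g(r)-r_i,P_{V^\perp}e\rangle=0.$$
The first term depends only on the $V$-components of $r$, and the second only on the $V^\perp$-components. The open set projects onto all of $V^n$ and onto all of $(V^\perp)^n$. So each term is locally constant everywhere. Both vanish at $r=0$. ∎

Call $y\in\partial C$ **good** if it has a unique outer unit normal $\nu$ and belongs to a cell whose rule is split by $\mathbb R\nu$. We then call $\nu$ a *good normal*.

**Lemma 4.3.** *Good points are dense in $\partial C$.*

*Proof.* Parametrize $\partial C$ locally as a Lipschitz graph. At almost every boundary point $y$, the parametrization and its compositions with all $\psi_r$, $r$ rational, are differentiable. Such a point has a unique outer unit normal $\nu$. All subgradients of $\psi_r$ at $y$ have the same tangential component. So, for rational $r$, the set $G_y(r)$ lies on a line parallel to $\nu$.

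Choose $z_0\in\Omega$ so that $[z_0,y)$ lies in none of the countably many separating hyperplanes and avoids their pairwise intersections. Let $g_1,g_2,\dots$ be the successive cell rules along this segment.

Suppose the sequence is infinite. Each subsequential limit $g$ satisfies $g(r)\in G_y(r)$. Also, $\langle g_l(r),y-z_0\rangle$ is monotone in $l$, and $\langle\nu,y-z_0\rangle>0$. Hence the limit is unique, and the sequence converges locally uniformly. This is impossible, because each jump attains the value 1 on $[0,1]^n$. So there is a last cell, and it contains $y$. Let $g$ be its rule.

Let $f'$ be a blow-up at $y$. Both $g(r)$ and $f'(r)$ lie in $G_y(r)$, so $g-f'$ is parallel to $\nu$. Moreover, $f'^\nu\le0$. By Lemma 2.3, $g^\nu(r)$ depends only on $r^\nu$ wherever it is positive. Translating along $\nu$ extends this to all profiles. ∎

**Lemma 4.4.** *Suppose $V$ splits every cell rule, and all wall normals and good normals lie in $V\cup V^\perp$. Then $V$ splits $f$.*

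*Proof.* If $a\notin C$, the segments from $a$ to $\Omega$ meet $\partial C$ in a nonempty relatively open set. The supporting halfspace at a good point of this set excludes $a$. So $C$ is the intersection of its supporting halfspaces at good points. It is therefore a product of sets in $V$ and $V^\perp$.

By (P), the $V$-factor of $g_z$ depends almost everywhere only on $P_Vz$, and likewise for $V^\perp$. Since $\nabla\psi_x(z)=-g_z(x)$ inside the cells, (6) separates into two problems. They involve only the $V$-components and the $V^\perp$-components of $x$, respectively. ∎

## 5. Proof of necessity

We prove by induction on $n$ that every irreducible rule in dimension $d\ge2$ is a twisted median or an arbitrated projection. For $n=1$, the rule is $P_C$. Let $n\ge2$, and assume the statement for $n-1$ agents in every dimension.

### 5.1 Equivariant rules

*Every irreducible equivariant $n$-agent rule $g$ in dimension at least two is a twisted median of three agents or an arbitrated projection with two principals.*

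Indeed, put $\tilde g=g(\cdot,0)$. Then
$$g(r)=r_n+\tilde g(r_1-r_n,\dots,r_{n-1}-r_n), \tag{10}$$
so $\tilde g$ is irreducible and the induction hypothesis applies to it.

We have $\tilde g(x)=\tilde g(tx)/t$. Letting $t\to\infty$ in its formula replaces every fixed point and finite constant by zero, and replaces $K$ by its recession cone. Condition (1) survives the limit. Now (10) turns a twisted median into a twisted median of three agents. By Lemma 2.2, it turns an arbitrated projection into one with two principals.

### 5.2 A dichotomy

Let $f$ be irreducible, with $d\ge2$. Its range has nonempty interior, since otherwise a line normal to the range would split $f$. We claim that one of the following holds.

- **Case A.** Every cell rule is a direct sum of scalar rules.
- **Case B.** Every cell rule is irreducible, and $C=E$.

Suppose a cell rule $g$ has an irreducible factor on $V$, with $\dim V\ge2$. Let $g'$ be adjacent across a wall with normal $e$. By Lemma 4.2, $e\in V\cup V^\perp$, so $V$ splits $g'$. If $e\perp V$, the factor is unchanged.

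Suppose $e\in V$ and the new factor is reducible. Some proper subspace of $V$ containing $e$ then splits $g'$: either one of the two summands, or $\mathbb Re$ by Lemma 4.2. By Lemma 4.1, this subspace also splits $g$, a contradiction.

So every cell rule has an irreducible factor on $V$. Lemmas 4.2 and 4.4 show that $V$ splits $f$, whence $V=E$. There are then no good boundary points, so $C=E$.

### 5.3 Case A

Call a line *active* in a cell if it splits the cell rule and the scalar factor is not a dictatorship. By Lemma 4.2, every partial axis of that rule is parallel or orthogonal to each active line. Hence activity of $\mathbb Re$ can change only across walls with normal $\pm e$.

Let $t=z^e$, where $z$ is interior to a cell in which $\mathbb Re$ is active. By (P), the line is active in every cell meeting a thin open slab around $H=\{y:y^e=t\}$. We claim that
$$P_H(C)\subseteq C. \tag{11}$$
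Good normals in the slab cannot be parallel to $e$, so they are orthogonal to it. By taking limits, each $y\in H\cap\partial C$ has an outer unit normal $\nu\perp e$. If $a\in C$ and $P_Ha\notin C$, take such a point $y$ on $[z,P_Ha]$. Then $\langle\nu,a-y\rangle=\langle\nu,P_Ha-y\rangle>0$, a contradiction.

Take two distinct active lines, possibly from different cells, with corresponding hyperplanes $H,H'$. By (11), alternating projections onto $H$ and $H'$ from a point of $C$ converge to a point of $C\cap H\cap H'$. Both lines are active in the cells near that point, so they are orthogonal.

Thus the active lines of all cells are spanned by orthonormal vectors $e_1,\dots,e_m$. Every wall normal $e$ is one of the $\pm e_k$. Indeed, its jump is nonlinear, so $g^e$ is nonlinear for one adjacent rule $g$, and $e$ cannot be orthogonal to all active lines of $g$.

By (P) and Lemma 4.1, for almost every $z$,
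$$g_z(r)=\sum_k W_k(z^k;r^k)e_k+\sum_iP_{U_i}r_i.$$
The second sum is the common linear factor on $\{e_1,\dots,e_m\}^\perp$, and the $U_i$ form an orthogonal decomposition of that space. Each $W_k(t;\cdot)$ is an equivariant scalar rule. It is pointwise nonincreasing in $t$ on the interval $I_k=\{z^k:z\in\Omega\}$.

Distinct dictatorships are incomparable, so at most one occurs among the rules $W_k(t;\cdot)$ for a given $k$. Let $E_i$ be the span of $U_i$ and those $e_k$ for which the dictatorship of $i$ occurs. The $E_i$ and the remaining lines $\mathbb Re_k$ decompose $E$ orthogonally, and each splits every cell rule.

A good normal either spans an active line or spans a line with some dictator $i$. In the second case it lies in $E_i$. Lemma 4.4 therefore applies to each summand. Since $f$ is irreducible and $d\ge2$, we may assume $E=E_1$.

Let $J_k$ be the closure of the interval of levels at which $W_k$ is the dictatorship of agent 1. Property (11) holds at all levels in the closure of the nonempty set $I_k\setminus J_k$. If this set had points on both sides of $J_k$, convexity would give (11) at every level in $I_k$. Then $C$ would be a product along $e_k$, and $\mathbb Re_k$ would split $f$ by Lemma 4.4.

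We may therefore choose the origin and the signs of the $e_k$ so that $0\in I_k$ and $J_k\cap I_k=I_k\cap(-\infty,0]$. Put
$$\beta_k=\sup I_k,\qquad K=C\cap\{z^k\le0\text{ for all }k\},\qquad z^-=z-\sum_k(z^k)_+e_k.$$
By (11), $K$ is nonempty and satisfies (1), and
$$C=\{z:z^-\in K,\ z^k\le\beta_k\text{ for all }k\}.$$

Write $s_k=(z^k)_+$. Up to a constant, the objective in (6) is
$$\tfrac12|z^--x_1|^2+\sum_k\int_0^{s_k}\bigl(t-W_k(t;x^k)\bigr)\,dt.$$
Let $\tau_k(x^k)$ minimize the $k$th integral over $s_k\in[0,\beta_k]$. Since $W_k(t;x^k)\le x_1^k$ for $t>0$, we have $\tau_k=0$ when $x_1^k\le0$. On the other hand, $(P_Kx_1)^k=0$ when $x_1^k\ge0$. So the point
$$P_Kx_1+\sum_k\tau_k(x^k)e_k$$
lies in $C$ and minimizes all terms simultaneously. It equals $f(x)$, and Lemma 2.2 finishes Case A.

### 5.4 Case B: partial axes

If there are no walls, $f$ equals its only cell rule and Section 5.1 applies. Otherwise every cell rule has a partial axis.

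*An irreducible twisted median of three agents has no partial axis.* Suppose $e$ were one, on a chamber in which the three reports satisfy $a^e<b^e<c^e$. Collinear profiles show that the selected coordinate is $b^e$. Take a unit vector $e'\perp e$ and
$$a=\sigma e'-\varepsilon e,\qquad b=0,\qquad c=2\sigma e'+\varepsilon e,\qquad \sigma=\pm1.$$
The two signs give the two orientations. If the frame in use does not have $e$ as an axis, the outcome is $a$ for small $\varepsilon>0$, although $a^e\ne b^e$. So both frames have axes $e,e'$, and the rule is reducible.

By Section 5.1, each cell rule is therefore an arbitrated projection with two principals. Fix one, $g$, with principals 1 and 2, and put $v=r_1-r_2$. By equivariance, any constant $\gamma_k$ is $\pm\infty$. The corresponding term of (2) depends only on $v$ and can be absorbed into the cone projection. Thus
$$g(r)=r_2+P_Lv+\sum_{k=1}^m\tau_k(r^k)e_k, \tag{12}$$
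where the cone $L$ satisfies (1) and each remaining $\gamma_k$ is nonconstant.

Call $e$ a **half-axis** of $L$ if $(P_Lv)^e$ depends only on $v^e$ on the halfspace $v^e>0$. By homogeneity and (4), it then equals $\lambda v^e$ there, with $\lambda\in\{0,1\}$. Each $e_k$ is a half-axis.

**Lemma 5.1.** *Suppose $g^e(r)$ depends only on $r^e$ when $r^e$ lies in some order chamber. Choose the sign of $e$ so that $v^e>0$ there. Then $e$ is a half-axis of $L$, while $-e$ is not. Moreover, $e$ equals some $e_k$ or is orthogonal to all of them.*

*Proof.* Suppose $e\ne\pm e_k$. Choose a non-principal $l$ on whom $\gamma_k$ depends. Then $\partial_l\tau_k$ takes each of the values 0 and 1 on a nonempty open set. By (4), on the given chamber,
$$\partial_l\tau_k(r^k)\,\langle e,e_k\rangle=\langle D_lg\,e,e_k\rangle=\partial_ls(r^e)\,\langle e,e_k\rangle.$$
The vectors $r^k$ and $r^e$ can be varied independently, so $e\perp e_k$.

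It follows that $g^e(r)-(P_Lv)^e$ depends only on $r^e$, for all $r$. Every positive value of $v^e$ occurs in the chamber, so $e$ is a half-axis. If $-e$ were also one, $\mathbb Re$ would split $g$. In particular, $e\ne-e_k$. ∎

### 5.5 Case B with no oblique walls

Suppose any two wall normals are parallel or orthogonal. For a wall normal $e$, the $e$-components of any two cell rules then differ by a function of $r^e$. So Lemma 5.1 applies to our fixed $g$ on every chamber where a wall normal to $e$ has positive jump.

We can therefore enlarge $e_1,\dots,e_m$ to an orthonormal family of half-axes of $L$ containing a normal of every wall. All jumps in direction $e_k$ vanish when $v^k\le0$.

Let $\lambda_k$ be the constant associated with the half-axis $e_k$. By Lemma 2.1,
$$v\longmapsto P_Lv-\sum_k\lambda_k(v^k)_+e_k$$
is projection onto a cone $K$. Indeed, where $v^k>0$, the subtraction replaces the Jacobian's eigenvalue on $e_k$ by zero. This cone satisfies (1). By (P), for almost every $z$,
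$$g_z(r)=r_2+P_Kv+\sum_k\sigma_k(z^k;r^k)e_k,$$
with $\sigma_k=0$ when $v^k\le0$.

Put $w=x_2+P_K(x_1-x_2)$. Up to a constant, the objective in (6) is
$$\tfrac12|z-w|^2-\sum_k\int_0^{z^k}\sigma_k(t;x^k)\,dt.$$
Its minimizer agrees with $w$ orthogonally to the $e_k$. If $x_1^k\le x_2^k$, its $k$th coordinate is $w^k$. Otherwise $w^k=x_2^k$, and that coordinate depends only on $x^k$. By Lemma 2.2, $f$ is an arbitrated projection.

### 5.6 Oblique walls do not occur when $d\ge3$

Take two nonparallel walls. Choose an open ball meeting both walls and the intersection of their hyperplanes. Cut it by finitely many separating hyperplanes, as in Section 4. Each facet of this arrangement carries a jump, possibly zero.

Consider a face of codimension two, with normal plane $\Pi$. Let $u_1,\dots,u_l\in\Pi$ be unit normals of the distinct hyperplanes through it. The $j$th hyperplane carries jumps $\phi_j,\phi_j'$ on the two sides of the face. Going around the face gives
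$$\sum_j(\phi_j-\phi_j')(r^{u_j})\,u_j=0. \tag{13}$$
Choose the reports generically in $u_j^\perp$. Every term except the $j$th is then differentiable, so $\phi_j-\phi_j'$ is differentiable at zero. Being positively homogeneous, it is linear.

Suppose one of these linear functions is nonzero. By (13), at least two are. For each such $j$ and almost every $r$, one of $\phi_j(r^{u_j})$ and $\phi_j'(r^{u_j})$ is positive. By Lemma 4.1, one of the surrounding cell rules then has a $u_j$-component with zero derivative along $(\Pi^\perp)^n$ near $r$.

This derivative is the same for all surrounding rules, since their differences depend only on the vectors $P_\Pi r_i$. Using two such indices $j$, we conclude that $\Pi$ splits these rules. This contradicts their irreducibility when $d\ge3$.

So $\phi_j=\phi_j'$ at every such face, and the jump is constant along each hyperplane within the ball. Now take a face on the hyperplanes of both original walls. Number their normals $u_1,u_2$, so that $\phi_1,\phi_2\not\equiv0$.

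Go halfway around the face, staying on one side of the first hyperplane. The first and last rules encountered satisfy
$$g^{u_1}(r)-g'^{u_1}(r)=\sum_{j\ge2}\pm\langle u_j,u_1\rangle\,\phi_j(r^{u_j}).$$
By Lemma 4.1, the left side is linear when $r^{u_1}$ lies in a chamber where $\phi_1>0$. Choose such a profile generically with all $r_i\in u_2^\perp$. The terms with $j\ge3$ are differentiable there, while $\phi_2(r^{u_2})$ is not. Hence $u_1\perp u_2$.

Section 5.5 therefore finishes Case B for $d\ge3$.

### 5.7 Oblique walls in the plane

Let $d=2$, and suppose oblique walls exist. Some cell has two nonparallel walls, since otherwise all cells would be parallel strips or halfplanes. Write its rule $g$ as in (12). Orient its wall normals as in Lemma 5.1, so that their jumps vanish when $v^e\le0$.

*The cone.* If $L$ is an orthogonal product of intervals, then either $L\in\{\{0\},E\}$ or each half-axis is a coordinate direction. In both cases the negative of a half-axis is a half-axis, contrary to Lemma 5.1. So $L$ is a sector whose angle is acute or obtuse.

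Let $a_1,a_2$ be its unit edge vectors and $\nu_1,\nu_2$ the corresponding outer unit normals. On the open quadrant $Q_j$ spanned by $a_j,\nu_j$, we have $DP_L=a_ja_j^{\mathsf T}$. These two matrices have no common eigenvector.

For a half-axis $e$, the halfplane $v^e>0$ meets some $Q_j$. By (4), it then misses the other, and $e\in\{a_j,\nu_j\}$. Since $\langle\nu_1,\nu_2\rangle=-\langle a_1,a_2\rangle$, the only possible half-axes are
$$a_1,a_2\ \text{ if }L\text{ is obtuse},\qquad \nu_1,\nu_2\ \text{ if }L\text{ is acute}.$$
Both occur as wall normals, and they are oblique. Lemma 5.1 now forces $m=0$. Thus $g(r)=r_2+P_Lv$.

*The cell.* Let $g'$ be adjacent across a wall with oriented normal $e$. It equals $g$, and hence $r_1$, when $r_1=r_2$. Monotonicity of the responses gives $r_2^e\le g'^e\le r_1^e$ when $v$ is a positive multiple of $e$.

On $v^e>0$, we have $g^e=r_1^e$ in the obtuse case and $g^e=r_2^e$ in the acute case. By Lemma 4.1, $e$ points out of the cell in the first case and into it in the second. The cell is therefore a sector with some vertex $o$. It is $o-L^*$ in the obtuse case and $o-L$ in the acute case.

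*The other cells.* Cells meet in common faces. So the neighbor across either ray also has a vertex at $o$, and the same description applies to it. Its principals are again 1 and 2, because $g'=r_1$ when $r_1=r_2$. By (5), we may keep them in the same order.

On $v^e>0$, the component $g'^e$ is whichever of $r_1^e,r_2^e$ differs from $g^e$. Thus $g'$ is determined, and acute and obtuse cones alternate. Going around $o$ determines all cells and their rules. By (6), **$f$ is determined by $o$ and one obtuse cone $L$ that occurs.**

*Identification.* Take $o=0$ and $L$ obtuse. For $b\in\operatorname{int}(-L^*)$, we have $\langle b,a_j\rangle<0<\langle b,\nu_j\rangle$, and the line $\mathbb Rb$ separates $Q_1$ from $Q_2$. Let $\tilde f$ be the twisted median of $x_1,x_2,0$ that uses the frame $(a_j,\nu_j)$ for the orientation of $(b+a_j,b,0)$.

For $v$ on the side containing $Q_j$ and small $\varepsilon>0$,
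$$\tilde f(b+\varepsilon v,b)=b+\varepsilon\Bigl(\langle v,a_j\rangle_+a_j+\min\{\langle v,\nu_j\rangle,0\}\nu_j\Bigr)=b+\varepsilon P_Lv.$$
So $\tilde f$ has a cell with the irreducible rule $r_2+P_Lv$. In particular, $\tilde f$ is irreducible and belongs to Case B.

By homogeneity, this cell is a cone. A quarter-turn commutes with $\tilde f$ and carries this cell to a different one, so the cell contains no halfplane. It is therefore a sector with vertex $0$. The preceding determination applies to $\tilde f$ as well, and gives $f=\tilde f$.

This completes the induction and the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

**Corollary 2.** Factors of an anonymous rule are anonymous. Consider an irreducible factor of dimension at least two.

It cannot be a twisted median. Exchanging two designated agents reverses the orientation, so anonymity would make it a coordinate-wise median in one frame.

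Suppose it is an arbitrated projection with a non-principal agent $l$. Then $D_lf$ is almost everywhere diagonal in a fixed orthonormal basis extending the $e_k$. By anonymity, so are all the $D_if$, contradicting irreducibility.

Hence $n=2$ and both agents are principals. If $m\ge1$, then $f^1$ depends only on $x^1$ when $x_1^1\ge x_2^1$. By anonymity this holds everywhere, again a contradiction. So $m=0$, and (5) shows that anonymity is equivalent to $K=K^*$. The scalar factors are described by Moulin's theorem. ∎

**Corollary 3.** The map is continuous by [J, Theorem 7.1], and its factors inherit both hypotheses. In an arbitrated factor, agent 1 can attain every point of $o+K$, so $K$ is bounded.

With two principals, $K=\{0\}$ and the factor is coordinate-wise. With one principal, some coordinate of the outcome is bounded below, contradicting unanimity. ∎

**Corollary 4.** A map with finite ratio is unanimous, hence continuous. In (a), it is coordinate-wise by Corollary 2.

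In (b), a dictatorship has the stated form and ratio $n-1$. A map with smaller ratio has bounded individual influence [J, Lemma 8.2], so Corollary 3 applies. Replace each twisted factor by the coordinate-wise median in its first frame. This does not increase the ratio. Indeed, reflection in an axis of that frame, through the fixed point if there is one, preserves distances, commutes with that median, and reverses orientation.

So in both parts we may assume that $f$ is coordinate-wise. We finish with the translation and reflection argument of [GH], also used in [J]. Put $u=\sum_ke_k$. As $t\to\infty$, the rules $f(x+tu)-tu$ converge to a rule with no larger ratio. Its coordinates are min–max functions $W_k$ without constants.

Replacing any $W_k$ by $W_k^*(t)=-W_k(-t)$ preserves the ratio. The cost is convex in the outcome. Hence any rule whose $k$th coordinate always lies between $W_k$ and $W_k^*$, for every $k$, has no larger ratio.

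In (a), each $W_k$ is an order statistic, and the median (the lower one if $n$ is even) lies between $W_k$ and $W_k^*$. In (b), use $\operatorname{med}(W_k,W_k^*,t_1)$. This is an odd min–max function without constants, so it has the stated form. ∎
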